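\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\AC}{\mathcal{AC}}
\newcommand{\Pf}{P_N^{\mathrm{free}}}
\title{Infinitesimal freeness for non-smooth test functions and perturbations of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the mean eigenvalue counting function of any self-adjoint polynomial in Gaussian, Haar-distributed and deterministic matrices stays within a constant of the one predicted by free probability. The constant depends only on the degree and the number of variables. It follows that asymptotic infinitesimal freeness of unitarily invariant matrices holds for perturbations of any rank and for absolutely continuous test functions. It fails for step functions.
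\end{abstract}
\maketitle

\section{Introduction}

Voiculescu's asymptotic freeness theorem \cite{Voi} reduces many questions on the spectra of large random matrices to computations with free variables. For example, let $A(N)$ and $B(N)$ be self-adjoint $N\times N$ matrices with spectral measures $\mu^A_N$ and $\mu^B_N$, let $U$ be a Haar unitary matrix, and let $\mu_N^C$ be the mean spectral measure of $C(N)=UA(N)U^*+B(N)$. If the norms stay bounded, then $\mu_N^C-\mu_N^A\boxplus\mu_N^B\to0$. When $B(N)$ has finite rank this says nothing about its effect, which is of order $1/N$. Shlyakhtenko \cite{Sh} showed that free probability captures that order too:
\begin{equation}\label{eq:intro}
\mu_N^C=\mu_N^A\boxplus\mu_N^B+o(1/N)
\end{equation}
in the sense of moments. His main theorem says, more generally, that unitarily invariant matrices and real or complex Gaussian matrices are asymptotically infinitesimally free, in the sense of \cite{BS}, from a fixed system of matrix units.

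This theorem has been extended in several directions. There are almost sure versions \cite{CHS,CDG} and versions for Wigner and band matrices \cite{Au}. In the unitarily invariant case the restriction on the rank can be dropped \cite{CS,DF,CDG}, while for real ensembles a different rule applies at full rank \cite{Mingo,CM,GM}. These results concern moments. The error in \eqref{eq:intro}, and in its analogs for other polynomials, is also known to be $o(1/N)$ against sufficiently smooth functions \cite{HT,CGP,ParU}; for polynomials in GUE and deterministic matrices it is $O(N^{-2})$ against functions of class $C^6$ \cite{Par}.

Eigenvalues, however, are counted by step functions, and for these much less is known. The optimal rate $O(1/N)$ for the mean distribution function holds for a single Wigner matrix \cite{GT}. For $C(N)$ the rate $N^{-1+\varepsilon}$ holds in the regular part of the bulk \cite{BES}. For polynomials in Wigner matrices there are local laws under stability conditions on the Dyson equation \cite{EKN}; see \cite{GHW} for recent progress on these conditions. For an arbitrary polynomial in GUE matrices, the best bound known to us that is uniform on the line is $N^{-c}$, with a small exponent $c$ depending on the degree \cite{BM}.

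In this paper we obtain the optimal rate for every polynomial, with no condition on the deterministic matrices or on the point of the spectrum.

\begin{theorem*}
Let $P_N$ be a self-adjoint polynomial in independent GUE, GOE, Haar unitary and Haar orthogonal $N\times N$ matrices and in arbitrary deterministic matrices. Let $\mu_N$ be its mean spectral measure. Let $\mu_N^{\mathrm{free}}$ be the law obtained when the random matrices are replaced by free semicircular variables and Haar unitaries, free from the deterministic matrices. Then
$$\sup_{x\in\mathbb R}\big|\mu_N((-\infty,x))-\mu_N^{\mathrm{free}}((-\infty,x))\big|\le \frac CN,$$
where $C$ depends only on the degree and the number of variables. If the polynomial is fixed, only GUE and Haar unitary matrices occur, and the deterministic matrices are bounded in norm, then
$$\int f\,d\mu_N=\int f\,d\mu_N^{\mathrm{free}}+o(1/N)$$
for every $f$ with $f'\in L^1(\mathbb R)$.
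\end{theorem*}

We also show that, with high probability, the random counting function is everywhere within $O(\log N)$ of the free one. For finite-rank perturbations of all the ensembles of \cite{Sh}, including the real ones, we show that the $1/N$ correction exists for absolutely continuous test functions. The orders $1/N$ and $\log N$ cannot be lowered, and $f'$ cannot be allowed to be a measure. We do not treat non-Gaussian Wigner matrices.

The proof counts the negative eigenvalues of a linear pencil. This number does not change under congruence, and we choose a congruence after which the resolvent at $\ii$ sees a bounded number of eigenvalues in every direction. We then pass from the free model to the random matrix along a Brownian motion. The error involves the inverse of the stability operator of the Dyson equation, which may be very large. The key point is that the noise is small in exactly the directions in which this inverse is large (Lemmas~\ref{lem:form} and~\ref{lem:drift}), so no stability assumption is needed.

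Several ingredients have precedents. Linearization comes from \cite{HT,And}. Interpolation between Gaussian and free variables is used in \cite{CGP,BBvH}, and our dynamics is related to the method of characteristics \cite{HL}. Norms adapted to the stability operator appear in \cite{AEK}. The choice of congruence is a variant of operator scaling \cite{Gur,MaiS}, and versions of formula \eqref{eq:Lambda} appear in \cite{Kar,CKMYZ}.

In \S2 we fix notation and prove two deterministic lemmas. In \S3 we treat Gaussian pencils, reduce Haar matrices to that case, and prove the main results. In \S4 we apply them to additive and multiplicative perturbations and show that they are sharp.

\section{Free models and counting functions.}

\subsection{Definition of the free model}
Let $\mathcal B$ be an orthonormal basis of the self-adjoint $N\times N$ matrices, for the inner product $\Tr(ee')$, such that $e^\top=\varsigma_e e$ with $\varsigma_e=\pm1$. For $S\in M_N$ we have
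\begin{equation}\label{eq:basis}
\sum_{e\in\mathcal B}eSe=\Tr (S)\,1,\qquad \sum_{e\in\mathcal B}eSe^\top=S^\top .
\end{equation}
A \emph{Gaussian matrix of type} $\epsilon\in\{0,1,-1\}$ is $N^{-1/2}\sum_e\sqrt{1+\epsilon\varsigma_e}\,z_ee$, where the $z_e$ are independent standard real Gaussians. Type $0$ is the GUE, type $1$ is the GOE, and type $-1$ is $\ii$ times a real antisymmetric matrix.

Let $(\mathcal M_N,\tau_N)$ be a tracial von Neumann algebra containing $(M_N,\frac1N\Tr)$, standard semicircular variables $s_\alpha$ and Haar unitaries $u_j$, all freely independent. On $M_m\otimes\mathcal M_N$ we write
$$\langle\,\cdot\,\rangle=\mathrm{id}\otimes N\tau_N,\qquad \Tr=\Tr_m\langle\,\cdot\,\rangle,$$
so that $\Tr$ extends the usual trace of $M_m\otimes M_N$. In products, $b\in M_m$ stands for $b\otimes1$. The blocks of $S\in M_m\otimes M_N$ are $S_{ij}\in M_N$, and $S^\Gamma$ has blocks $S_{ij}^\top$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm, which on $M_m$ is computed with $\Tr_m$. The notation $\lesssim$ hides a constant depending only on $m$.

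For self-adjoint $L$ put $\nu(L)=\Tr 1_{(-\infty,0)}(L)$. Sylvester's law holds:
\begin{equation}\label{eq:sylv}
\nu(S^*LS)=\nu(L)\quad\text{for invertible }S.
\end{equation}
Indeed, the form of $S^*LS$ is strictly negative on the image under $S^{-1}$ of the negative spectral subspace of $L$. The projection onto this image has trace $\nu(L)$ and meets $1_{[0,\infty)}(S^*LS)$ trivially. So $\nu(L)\le\nu(S^*LS)$, and the roles can be exchanged.

With the principal logarithm, $-\im\log(x-\ii)-\re(x-\ii)^{-1}=\int_x^\infty2(1+r^2)^{-2}dr$. This differs from $\pi1_{x<0}$ by at most $\pi/(1+x^2)$. Hence
\begin{equation}\label{eq:smooth}
\Big|\nu(L)+\frac1\pi\im\Tr\log(L-\ii)+\frac1\pi\re\Tr(L-\ii)^{-1}\Big|\le\Tr(1+L^2)^{-1}.
\end{equation}

\subsection{A normalization by congruence}

\begin{lemma}\label{lem:scale}
Let $L\in M_m\otimes\mathcal M_N$ be self-adjoint with $\Tr\log|L|>-\infty$, and let $0<K\le N$. There is an invertible $b\in M_m$ such that $v(b)=\langle(1+(b^*Lb)^2)^{-1}\rangle$ satisfies $\|v(b)-K\|\le1$.
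\end{lemma}

\begin{proof}
Put $F(b)=\frac12\Tr\log(1+(b^*Lb)^2)-2(N-K)\log|\det b|$. We have $\frac12\log(1+x^2)\ge(1-K/N)\log|x|$. Multiplicativity of the Fuglede--Kadison determinant \cite{FK} gives $\Tr\log|b^*Lb|=\Tr\log|L|+2N\log|\det b|$. Therefore $F\ge(1-K/N)\Tr\log|L|$.

For $c=c^*$, the derivative of $F(b(1+rc))$ at $r=0$ is $2\Tr_m(c(K-v(b)))$. Since $0\le v\le N$, the equation $\dot b=b(v(b)-K)$ has a global solution in $GL_m$, along which $\dot F=-2\|v-K\|_2^2$. As $F$ is bounded below, $\inf\|v-K\|_2=0$.
\end{proof}

\subsection{A criterion for non-smooth test functions}
Let $\AC$ be the set of locally absolutely continuous $f$ such that $\int|f'(x)|(1+|x|)^{-k}dx<\infty$ for some $k$. It contains all polynomials and all Lipschitz functions.

\begin{lemma}\label{lem:weak}
Let $\zeta_N$ be measurable functions with $|\zeta_N|\le C$. Assume that, for some $x_0>0$ and all $k$, $\sup_{|x|>x_0}|x|^k|\zeta_N(x)|\to0$. If $\int f'\zeta_N$ converges for all polynomials $f$, then there is a bounded, compactly supported $\zeta$ such that $\int f'\zeta_N\to\int f'\zeta$ for all $f\in\AC$. If the limits vanish for polynomials, then $\zeta=0$.
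\end{lemma}

\begin{proof}
The integral over $|x|>x_0$ tends to zero. The $\zeta_N$ are bounded in $L^\infty[-x_0,x_0]$ and polynomials are dense in $L^1[-x_0,x_0]$, so the $\zeta_N$ converge weak-$*$ there.
\end{proof}

\section{Free approximation for random matrices}

We first prove the counting estimate for Gaussian linear pencils. The main results are stated and proved in \S\ref{sec:main}. If all Gaussian matrices are GUE, then \S\ref{sec:real} is not needed.

\subsection{Gaussian pencils.}\label{sec:pencil}
Fix a self-adjoint $A\in M_m\otimes M_N$, finitely many self-adjoint $a_\alpha\in M_m$, and types $\epsilon_\alpha$. The letter $h$ runs over the matrices $\sqrt{1+\epsilon_\alpha\varsigma_e}\,a_\alpha\otimes e$, indexed by the pairs $(\alpha,e)$. Let $\beta_h$ be independent standard Brownian motions. For $0\le t\le1$ and self-adjoint $H\in M_m\otimes M_N$ put
$$H_t=A+\sum_h\beta_h(t)h,\qquad L(t,H)=H+\sqrt{(1-t)N}\sum_\alpha a_\alpha\otimes s_\alpha,\qquad L_t=L(t,H_t).$$
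Then $L_1=H_1=A+\sqrt N\sum a_\alpha\otimes X_\alpha$, with $X_\alpha$ independent Gaussian matrices of types $\epsilon_\alpha$, and $L_0$ is the corresponding free model.

Let $\eta(b)=\sum a_\alpha ba_\alpha$ and $\eta_t=(1-t)\eta$. For $W\in M_m$ with $w=\im W>0$, consider the functions of $(t,H,W)$
$$\Lambda=\Tr\log(L(t,H)-W),\qquad g=\langle(L(t,H)-W)^{-1}\rangle=-\nabla_W\Lambda .$$
They are holomorphic in $W$, and the gradient refers to the pairing $\Tr_m(bb')$. The subordination formula for operator-valued semicircular variables (see \cite{Male} or \cite[Chapters 9, 10]{MS}) states that
\begin{equation}\label{eq:sub}
g=\langle R\rangle,\qquad\text{where }R=(H-Z)^{-1},\quad Z=W+\eta_t(g).
\end{equation}
Put $v=\im g>0$, $y=\im Z=w+\eta_t(v)$ and $T(B)=\langle RBR\rangle$. Note that
$$\im R=RyR^*=R^*yR,\qquad\|y^{1/2}Ry^{1/2}\|\le1.$$

For $c,c'\in M_m$ let $\cE=c'R-R^*c$ and $\cC_\alpha=ca_\alpha-a_\alpha c'$, and define
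$$\cD(c,c')=\|y^{1/2}\cE y^{1/2}\|_2^2+(1-t)\sum_\alpha\|v^{1/2}\cC_\alpha v^{1/2}\|_2^2+\|v^{1/2}cw^{1/2}\|_2^2+\|w^{1/2}c'v^{1/2}\|_2^2 .$$
This is a positive definite Hermitian form on $M_m\oplus M_m$. It is invariant under $\iota(c,c')=(c'^*,c^*)$, which sends $\cE$ to $-\cE^*$ and $\cC_\alpha$ to $-\cC_\alpha^*$.

\begin{lemma}\label{lem:form}
Let $\delta=vc$, $B=yc'$ and $\cV=1+2\ii Ry$. Then $\cV^*y\cV=y$, and
\begin{gather}
\cD(c,c')=2\re\Tr_m\big(yc^*(\delta-TB)\big)+2\re\Tr_m\big(vc'^*(B-\eta_t\delta)\big),\label{eq:energy}\\
2\ii RBR=Rc-c'R+\cV\cE.\label{eq:gauge}
\end{gather}
\end{lemma}

\begin{proof}
Since $\langle RyR^*\rangle=v$, the first term of $\cD$ equals
$$\Tr_m(vc'^*yc')+\Tr_m(yc^*vc)-2\re\Tr_m(yc^*TB).$$
The second equals
$$\Tr_m(\eta_t(v)c^*vc)+\Tr_m(vc'^*\eta_t(v)c')-2\re\Tr_m(vc'^*\eta_t\delta).$$
Adding the last two terms of $\cD$ replaces $\eta_t(v)$ by $y$ here, and \eqref{eq:energy} follows. The other two identities follow by expanding and using $R-R^*=2\ii RyR^*=2\ii R^*yR$.
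\end{proof}

If $\delta=T\eta_t\delta$, then \eqref{eq:energy} with $B=\eta_t\delta$ gives $\delta=0$. Thus $1-T\eta_t$ is invertible. The function $g$ is continuous, so by \eqref{eq:sub} and the implicit function theorem it is smooth in $(t,H,W)$, up to $t=1$. Moreover,
\begin{equation}\label{eq:Lambda}
\Lambda=\Tr\log(H-Z)+\tfrac12\Tr_m(g\,\eta_t g),
\end{equation}
because both sides have $W$-gradient $-g$ and their difference tends to $0$ as $W\to\ii\infty$.

Write $\partial_h$ for the derivative in $H$ in the direction $h$, and put $\xi_h=\langle RhR\rangle$, $\delta_h=-\partial_hg$ and $B_h=-\partial_hZ$. From \eqref{eq:sub},
\begin{equation}\label{eq:lin}
B_h=\eta_t\delta_h,\qquad\delta_h=TB_h+\xi_h.
\end{equation}
From \eqref{eq:Lambda},
$$\partial_t\Lambda=\tfrac12\Tr_m(g\,\eta g),\qquad\partial_h\Lambda=\Tr(Rh),\qquad\partial_h^2\Lambda=-\Tr(RhRh)-\Tr_m(B_h\xi_h).$$
By \eqref{eq:basis}, $\sum_hhRh=\eta(g)+\sum\epsilon_\alpha a_\alpha R^\Gamma a_\alpha$. So, along $(t,H_t)$ and for fixed $W$, It\^o's formula gives
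\begin{equation}\label{eq:ito}
d\Lambda=\sum_h\Tr(Rh)\,d\beta_h-\tfrac12(\fb+\fe)\,dt,\qquad dg=-\sum_h\delta_h\,d\beta_h+\gamma\,dt,
\end{equation}
where
$$\fb=\sum_h\Tr_m(B_h\xi_h),\qquad\fe=\sum_\alpha\epsilon_\alpha\Tr(Ra_\alpha R^\Gamma a_\alpha),\qquad\gamma=\tfrac12\nabla_W(\fb+\fe).$$

Fix $K\ge4$; the constants in $\lesssim$ will not depend on it. We call $(t,H)$ \emph{balanced} if $K/2\le\im g(t,H,\ii)\le2K$. After a unitary conjugation in $M_m$ we may assume that $\eta(1)=\operatorname{diag}(\sigma_j)$. Then $\sum_{\alpha,k}|a_{\alpha,jk}|^2=\sigma_j$. Put $\omega_j=1+K(1-t)\sigma_j$, $\Omega=\operatorname{diag}(\omega_j)$, and
$$\kappa=\sum_j\frac{\sigma_j}{\omega_j^2},\qquad\rho=\sum_j\frac{K\sigma_j}{\omega_j},\qquad\phi=\sum_j\frac{\sqrt{\omega_j-1}}{\omega_j}.$$
These functions of $t$ satisfy
\begin{equation}\label{eq:rates}
K\kappa\le\frac{\phi^2}{1-t},\qquad\rho\le\frac m{1-t},\qquad\phi\le m,\qquad\int_0^1\frac{\phi\,dt}{1-t}\le\pi m .
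\end{equation}
We write $\check Y=\Omega^{-1/2}Y\Omega^{-1/2}$. From $2/(\omega_j\omega_k)\le\omega_j^{-2}+\omega_k^{-2}$ we get
\begin{equation}\label{eq:acheck}
\sum_\alpha\|\check a_\alpha\|_2^2\le\kappa .
\end{equation}

\begin{lemma}\label{lem:drift}
Let $(t,H)$ be balanced, $t<1$ and $\|W-\ii\|\le1/4$. Then
$$|\fb|\lesssim\kappa,\qquad\sum_h\|\delta_h\|_2^2\lesssim K\kappa,\qquad\sum_h|\Tr(Rh)|^2\lesssim\rho .$$
At $W=\ii$ we also have $\|\nabla_W\fb\|\lesssim\kappa$.
\end{lemma}

\begin{proof}
Write $G_W=(L(t,H)-W)^{-1}$. Then $G_W=G_\ii Q$ with $Q=1+(W-\ii)G_W$ and $\|Q-1\|\le1/3$. Comparing $\im G_W=G_\ii QwQ^*G_\ii^*$ with $\im G_\ii=G_\ii G_\ii^*$ gives $K/6\le v\le5K$. Hence $w$, $v$ and $y$ are comparable, as positive matrices, with $1$, $K$ and $\Omega$. Since $\Tr(RyR^*)=\Tr(R^*yR)=\Tr_mv$, we obtain
\begin{equation}\label{eq:R}
\|R_{jk}\|_2^2\lesssim\frac K{\max(\omega_j,\omega_k)},\qquad\|\Omega^{1/2}R\,\Omega^{1/2}\|\lesssim1 .
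\end{equation}
Parseval's identity gives, for $b\in M_m$ and $S\in M_m\otimes M_N$,
\begin{equation}\label{eq:pars}
\sum_e|\Tr((b\otimes e)S)|^2=\Big\|\sum_{j,k}b_{jk}S_{kj}\Big\|_2^2\lesssim\sum_{j,k}|b_{jk}|^2\|S_{kj}\|_2^2 .
\end{equation}
Together with \eqref{eq:R}, this proves the third estimate.

Now take any $(c,c')$, and write $\cD=\cD(c,c')$. By the definition of $\cD$ and the identity $\cV^*y\cV=y$,
\begin{equation}\label{eq:coerc}
K\big(\|c\|_2^2+\|c'\|_2^2\big)+(1-t)K^2\sum_\alpha\|\cC_\alpha\|_2^2+\|\Omega^{1/2}\cV\cE\,\Omega^{1/2}\|_2^2\lesssim\cD .
\end{equation}
Given $j,k$, let $n\in\{j,k\}$ be the index with the larger $\sigma_n$. Cauchy--Schwarz gives $\sum_\alpha|\cC_{\alpha,jk}|^2\le2\sigma_n(\|c\|_2^2+\|c'\|_2^2)$. Thus
\begin{equation}\label{eq:C}
\sum_\alpha|\cC_{\alpha,jk}|^2\lesssim\cD\min\Big(\frac{\sigma_n}K,\frac1{(1-t)K^2}\Big)\lesssim\frac{\sigma_n}{K\omega_n}\,\cD .
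\end{equation}

Define linear functionals by $\ell_h(c,c')=\Tr_m(yc'\xi_h)=\Tr(hRyc'R)$. By \eqref{eq:gauge},
$$2\ii\,\ell_h(c,c')=\sqrt{1+\epsilon_\alpha\varsigma_e}\,\Big(\Tr((\cC_\alpha\otimes e)R)+\Tr((a_\alpha\otimes e)\cV\cE)\Big).$$
We apply \eqref{eq:pars} to both terms. For the first we use \eqref{eq:R} and \eqref{eq:C}, and for the second \eqref{eq:acheck} and \eqref{eq:coerc}. The result is the key inequality
$$\sum_h|\ell_h(c,c')|^2\lesssim\kappa\,\cD(c,c').$$
Let $\|\ell_h\|$ be the norm dual to $\cD^{1/2}$. Summing over a $\cD$-orthonormal basis, which has $2m^2$ elements, we get $\sum_h\|\ell_h\|^2\lesssim\kappa$.

Finally, let $z_h=(v^{-1}\delta_h,y^{-1}B_h)$. By \eqref{eq:energy} and \eqref{eq:lin},
$$\cD(z_h)=2\re\ell_h(\iota z_h)\le2\|\ell_h\|\,\cD(z_h)^{1/2},$$
so $\cD(z_h)\le4\|\ell_h\|^2$. Therefore $|\Tr_m(B_h\xi_h)|=|\ell_h(z_h)|\le2\|\ell_h\|^2$. By \eqref{eq:coerc}, also $\|\delta_h\|_2^2\lesssim K\cD(z_h)\lesssim K\|\ell_h\|^2$. Summing over $h$ gives the first two estimates. The bound on $\nabla_W\fb$ follows by Cauchy's inequality, since $\fb$ is holomorphic in $W$.
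\end{proof}

From now on $W=\ii$. When $(0,A)$ is balanced, we let $t_*$ be the infimum of the times at which $(t,H_t)$ is not balanced, with $t_*=1$ if there are none. By continuity, $(t,H_t)$ is balanced for $t\le t_*$.

\subsection{Real Gaussian matrices.}\label{sec:real}
The term $\fe$ vanishes for the GUE. In general its integral can be of order $\log N$, but the imaginary part is smaller.

\begin{lemma}\label{lem:real}
(a) If $(t,H)$ is balanced and $t<1$, then $|\fe|\lesssim\rho$ and $\|\nabla_W\fe\|\lesssim\phi/(1-t)$. Consequently $\|\gamma\|\lesssim\phi/(1-t)$.

(b) If $(0,A)$ is balanced, then $\E\int_0^{t_*}|\im\fe|\,dt\lesssim1$.
\end{lemma}

\begin{proof}
For $a,b\in M_m$ and $S,S'\in M_m\otimes M_N$,
\begin{equation}\label{eq:twist}
\Tr(SaS'^\Gamma b)=\sum_{i,j,k,l}\Tr(S_{ij}S_{kl}'^\top)\,a_{jk}b_{li}=\Tr(S'bS^\Gamma a).
\end{equation}

(a) By \eqref{eq:R}, each quadruple $(i,j,k,l)$ contributes $\lesssim K\sqrt{\sigma_j\sigma_l/(\omega_j\omega_l)}\le\rho$ to $\fe$.

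Let a dot denote the derivative in a direction $\dot W$ of norm $1$, and put $(c,c')=(v^{-1}\dot g,y^{-1}\dot Z)$. Then $\dot g=T\dot Z$ and $\dot Z-\eta_t\dot g=\dot W$. By \eqref{eq:energy} and \eqref{eq:coerc}, $\cD\lesssim K\|c'\|_2\lesssim\sqrt{K\cD}$, so $\cD\lesssim K$. Since $\dot R=R\dot ZR$, identities \eqref{eq:gauge} and \eqref{eq:twist} give
$$\ii\,\dot\fe=\sum_\alpha\epsilon_\alpha\Big(\Tr(R\,\cC_\alpha R^\Gamma a_\alpha)+\Tr(\cV\cE a_\alpha R^\Gamma a_\alpha)\Big).$$
Expand as in \eqref{eq:twist} and apply Cauchy--Schwarz in $\alpha$. In the first sum, \eqref{eq:R} and \eqref{eq:C} bound the square of the contribution of $(i,j,k,l)$ by a constant times
$$\frac{\sigma_n\cD}{K\omega_n}\cdot\frac K{\omega_n}\cdot\frac{K\sigma_{n'}}{\omega_{n'}}\le\cD\kappa\rho,$$
where $(n,n')=(j,l)$ if $\sigma_j\ge\sigma_k$ and $(n,n')=(k,i)$ otherwise. In the second sum, \eqref{eq:R} and \eqref{eq:coerc} bound it by a constant times
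$$\frac{\cD}{\omega_i\omega_j}\cdot\frac K{\omega_l}\cdot\sigma_j\min(\sigma_i,\sigma_l)\le\cD\kappa\rho .$$
Thus $|\dot\fe|\lesssim\sqrt{K\kappa\rho}\lesssim\phi/(1-t)$. The bound on $\gamma$ now follows from Lemma~\ref{lem:drift} and \eqref{eq:rates}.

(b) \emph{Step 1: an $m^2\times m^2$ matrix.} Define elements of $M_m\otimes M_m$ by
$$\Theta(S,S')=\sum\Tr(S_{ij}S_{kl}'^\top)\,E_{ij}\otimes E_{kl},\qquad\tilde\eta=\sum_\alpha\epsilon_\alpha a_\alpha\otimes a_\alpha,$$
and put $\Theta_t=\Theta(R,R)$ and $\cL=(1-t)\Theta_t\tilde\eta$. The flip $F$ of $\mathbb C^m\otimes\mathbb C^m$ commutes with $\cL$, and $(1-t)\fe=\Tr_{m^2}(F\cL)$ by \eqref{eq:twist}. So, if $\lambda_j$ are the eigenvalues of $\cL$,
\begin{equation}\label{eq:eig}
(1-t)|\im\fe|\le\sum_j|\im\lambda_j| .
\end{equation}
We will show that $\cL$ nearly solves a Riccati equation.

\emph{Step 2: weighted bounds.} Let $t<t_*$, $J=\Omega^{1/4}\otimes\Omega^{1/4}$ and $\|Q\|_*=K^{-1}\|JQJ\|$. By \eqref{eq:R}, $\|\Omega^{1/4}R\,\Omega^{1/4}\|_2\lesssim K^{1/2}$. Also by \eqref{eq:R}, the blocks of $\Omega^{1/4}R\,\Omega^{1/2}$ and of $\Omega^{1/2}R\,\Omega^{1/4}$ have Schatten $4$-norm $\lesssim K^{1/4}$. H\"older's inequality therefore gives
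\begin{equation}\label{eq:T1}
\|\Theta_t\|_*\lesssim1,\qquad\|\Theta(RYR,R)\|_*\lesssim\|\check Y\|,\qquad\|\Theta(RYR,RY'R)\|_*\lesssim\|\check Y\|\,\|\check Y'\| .
\end{equation}
Combined with Parseval's identity in $e$ and \eqref{eq:acheck}, it gives
\begin{equation}\label{eq:T2}
\sum_h\|\Theta(RhR,S)\|_*^2\lesssim\frac\kappa K\,\|\Omega^{1/2}S\,\Omega^{1/2}\|^2 .
\end{equation}
The same bounds hold with the arguments of $\Theta$ exchanged. By \eqref{eq:basis}, the coefficient of $E_{ij}\otimes E_{kl}$ in $\sum_h\Theta(RhR,RhR)-\Theta_t\tilde\eta\Theta_t$ is
$$\sum_{\alpha,p,q,r,s}a_{\alpha,rs}a_{\alpha,pq}\Tr(R_{ir}R_{ql}R_{sj}^\top R_{kp}^\top).$$
The $4$-norm bounds and \eqref{eq:acheck} then show that
\begin{equation}\label{eq:T3}
\Big\|\sum_h\Theta(RhR,RhR)-\Theta_t\tilde\eta\Theta_t\Big\|_*\lesssim\kappa .
\end{equation}
Finally, $K(1-t)\sum_\alpha|a_{\alpha,ij}|^2\le\min(\omega_i,\omega_j)$ gives $K(1-t)\|J^{-1}\tilde\eta J^{-1}\|\lesssim1$. In particular $\|J\cL J^{-1}\|\lesssim1$.

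\emph{Step 3: the equation for $\cL$.} Applying It\^o's formula to \eqref{eq:sub} and using \eqref{eq:ito}, we find
\begin{gather*}
dR=-\sum_hR(h+B_h)R\,d\beta_h+R\,\Xi R\,dt,\\
\Xi=\eta_t\gamma+\sum_\alpha\epsilon_\alpha a_\alpha R^\Gamma a_\alpha+\sum_h(hRB_h+B_hRh+B_hRB_h).
\end{gather*}
The map $\eta_t$ is completely positive and $\eta_t(1)\le\Omega/K$, so $\|\Omega^{-1/2}\eta_t(b)\Omega^{-1/2}\|\le\|b\|/K$. By Lemma~\ref{lem:drift}, $\sum_h\|\check B_h\|^2\lesssim\kappa/K$.

For scalars $\theta_h$, \eqref{eq:acheck} gives $\|\sum\theta_h\check h\|_2^2\le2\kappa\sum|\theta_h|^2$. Taking for $\theta_h$ a fixed entry of $\check B_h$, we see that the mixed terms contribute $\lesssim\kappa$ to $\|\check\Xi\|$. So do the terms $a_\alpha R^\Gamma a_\alpha$ and $B_hRB_h$, by \eqref{eq:R}. Hence $\|\check\Xi\|\lesssim\phi/(1-t)$. In the same way, expanding $\check B_h$ in matrix units and using \eqref{eq:T2} gives $\|\sum_h\Theta(RhR,RB_hR)\|_*\lesssim\kappa/K$.

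Together with \eqref{eq:T1}--\eqref{eq:T3}, this shows that $d\Theta_t=\Theta_t\tilde\eta\Theta_t\,dt+d\mathcal R$. In the norm $\|\cdot\|_*$, the drift of $\mathcal R$ is $\lesssim\phi/(1-t)$ and its quadratic variation grows at rate $\lesssim\phi^2/(1-t)$. Therefore
$$d\cL=(\cL^2-\cL)\frac{dt}{1-t}+(1-t)\,d\mathcal R\,\tilde\eta,$$
and the last term obeys the same bounds in the norm $\|J\cdot J^{-1}\|$.

\emph{Step 4: a Lyapunov function.} Let $1-t_n=(1-\theta)^n$, where $\theta\le1/2$ is a small positive constant depending on $m$. On $[t_n,t_{n+1}]$ the quantities $\omega_j$ and $\phi$ change by bounded factors, so we may freeze $J$ at time $t_n$. On the event $t_n<t_*$, let $\mathcal K$ solve $(1-t)\mathcal K'=\mathcal K^2-\mathcal K$ with $\mathcal K(t_n)=\cL(t_n)$. For small $\theta$ we have $\|J\mathcal KJ^{-1}\|\lesssim1$ on this interval.

Let $r_n$ be the supremum of $\|J(\cL-\mathcal K)J^{-1}\|$ over $[t_n,t_{n+1}\wedge t_*]$, with $r_n=0$ if $t_n\ge t_*$. The inequalities of Gronwall and Doob give $\E r_n\lesssim\phi(t_n)$. By the Ostrowski--Elsner theorem \cite[\S VIII.1]{Bh}, the eigenvalues of $\cL$ and $\mathcal K$ can be matched up to an error $\lesssim r_n^{1/m^2}$.

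Each eigenvalue of $\mathcal K$ solves $(1-t)\lambda'=\lambda^2-\lambda$. Along this equation, the Lipschitz function $\psi(\lambda)=|\lambda|/(|\lambda|+|1-\lambda|)$ satisfies $(1-t)\psi'=-\psi(1-\psi)$. We also have $|\im\lambda|\le2|\lambda||1-\lambda|$, which is $\lesssim\psi(1-\psi)$ for $|\lambda|\lesssim1$. Put $\Psi(t)=\sum_j\psi(\lambda_j(t))\in[0,m^2]$. By \eqref{eq:eig} there are constants $C,C'$ depending on $m$ such that
$$\int_{t_n\wedge t_*}^{t_{n+1}\wedge t_*}|\im\fe|\,dt\le C\big(\Psi(t_n\wedge t_*)-\Psi(t_{n+1}\wedge t_*)\big)+C'r_n^{1/m^2}.$$
The first terms telescope. The second have total expectation $\lesssim\sum_n\phi(t_n)^{1/m^2}$. This is $\lesssim1$, because each $\omega_j(t_n)-1$ is a geometric sequence and $\sqrt x/(1+x)\le\min(x,1/x)^{1/2}$.
\end{proof}

\subsection{Counting negative eigenvalues.}

\begin{lemma}\label{lem:pencil}
For every pencil as in \S\ref{sec:pencil}, $|\E\nu(H_1)-\nu(L_0)|\le C_m$. Moreover, for $q>0$ and $N\ge2$,
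$$\mathbb P\big(|\nu(H_1)-\nu(L_0)|>C_{m,q}\log N\big)\le N^{-q}.$$
The constants depend only on the indicated parameters.
\end{lemma}

\begin{proof}
We will choose $K\ge4$ separately for the two claims. If $K>N$, then $|\nu(H_1)-\nu(L_0)|\le mK$, which will suffice. So assume $K\le N$.

By Fubini's theorem, $\Tr\log|L_0+\varepsilon|>-\infty$ for almost every $\varepsilon>0$. Also $\nu(S+\varepsilon)\to\nu(S)$ as $\varepsilon\downarrow0$, for every self-adjoint $S$. So it is enough to prove the bounds below when $\Tr\log|L_0|>-\infty$. By Lemma~\ref{lem:scale} and \eqref{eq:sylv}, after replacing $A$ and $a_\alpha$ by $b^*Ab$ and $b^*a_\alpha b$ we may assume that $\|\im g_0-K\|\le1$ and that $\eta(1)$ is diagonal. Here $g_t$ and $\Lambda_t$ denote the values at $(t,H_t,\ii)$.

By \eqref{eq:ito}, \eqref{eq:rates} and Lemmas~\ref{lem:drift} and~\ref{lem:real}(a), the process $g_{t\wedge t_*}-g_0$ is the sum of a term of total variation $\lesssim1$ and a continuous martingale with quadratic variation $\lesssim1$. If $t_*<1$, then $\|g_{t_*}-g_0\|\ge K/4$. The exponential martingale inequality gives, for some $c=c(m)>0$,
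\begin{equation}\label{eq:exit}
\mathbb P(t_*<1)\le\mathbb P(\|g_{t_*}-g_0\|\ge K/4)\lesssim e^{-cK^2}.
\end{equation}
At balanced points the right side of \eqref{eq:smooth} is at most $2mK$. Hence
\begin{equation}\label{eq:diff}
\Big|\nu(L_{t_*})-\nu(L_0)+\frac1\pi\im(\Lambda_{t_*}-\Lambda_0)+\frac1\pi\re\Tr_m(g_{t_*}-g_0)\Big|\le4mK .
\end{equation}

For the first claim, fix $K=K(m)$ so large that $\mathbb P(t_*<1)\le1/2$. By \eqref{eq:ito} and Lemmas~\ref{lem:drift} and~\ref{lem:real}(b), $|\E\im(\Lambda_{t_*}-\Lambda_0)|\lesssim1$. So \eqref{eq:diff} gives $|\E\nu(L_{t_*})-\nu(L_0)|\le C$ with $C=C(m)$.

Let $\Phi\le mN$ be the supremum of $|\E\nu(H_1)-\nu(L_0)|$ over all pencils with the given $m$ and $N$. Conditionally on the past at time $t_*$, the matrix $H_1$ is a Gaussian pencil with constant term $H_{t_*}$ and coefficients $\sqrt{1-t_*}\,a_\alpha$. Its free model is $L_{t_*}$, and the two coincide if $t_*=1$. Therefore
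$$|\E\nu(H_1)-\E\nu(L_{t_*})|\le\Phi\,\mathbb P(t_*<1)\le\Phi/2 .$$
Thus $\Phi\le C+\Phi/2$, and $\Phi\le2C$.

For the second claim, take $K=C_1\log N$. Since $\im R\le y^{-1}$, at $t=0$ we have $K/2\le v\le Ny^{-1}$, and so $\omega_j(0)\lesssim N$. Hence $\int_0^1\rho\,dt=\sum_j\log\omega_j(0)\lesssim\log N$. By Lemmas~\ref{lem:drift} and~\ref{lem:real}(a), both the total drift and the quadratic variation of $\Lambda$ on $[0,t_*]$ are $\lesssim\log N$. So, for $C_2$ large in terms of $m$ and $q$, we have $|\Lambda_{t_*}-\Lambda_0|\le C_2\log N$ with probability at least $1-N^{-q}/2$. For $C_1$ large, the probabilities in \eqref{eq:exit} are at most $N^{-q}/2$. Now apply \eqref{eq:diff}.
\end{proof}

\subsection{Unitarily and orthogonally invariant matrices.}
The Haar case can be reduced to the Gaussian case, because Lemma~\ref{lem:pencil} is uniform in the constant term. Let
$$\chi(x)=\frac{1+\ii\sqrt2\,x}{1-\ii\sqrt2\,x}=\frac2{1-\ii\sqrt2\,x}-1 .$$

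\begin{lemma}\label{lem:haar}
(a) Let $U'$ be Haar distributed on $U(N)$ (respectively $O(N)$), and let $X',X''$ be Gaussian of type $0$ (respectively $-1$), all three independent. Then $\chi(X')\chi(X'')U'$ has the same law as $U'$.

(b) Let $s',s''$ be standard semicircular variables, free from each other and from a unital $*$-algebra $\mathcal Q$. For every unitary $U'\in\mathcal Q$, the operator $\chi(s')\chi(s'')U'$ is a Haar unitary free from $\mathcal Q$.
\end{lemma}

\begin{proof}
The matrices $\chi(X')$ and $\chi(X'')$ are unitary, and they are real for type $-1$. This gives (a).

For a standard semicircular variable, $\tau((1+2s^2)^{-1})=1/2$, and so $\tau(\chi(s))=0$. By freeness, $u=\chi(s')\chi(s'')$ is a Haar unitary free from $\mathcal Q$. This property is equivalent to the vanishing of $\tau(b_0u^{\pm1}b_1\cdots u^{\pm1}b_n)$ whenever $n\ge1$, $b_j\in\mathcal Q$, and each $b_j$ standing between opposite exponents is centered. The latter condition is preserved when $u$ is replaced by $uU'$.
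\end{proof}

\subsection{Free approximation to order $1/N$.}\label{sec:main}
Let $X=(X_\alpha)$ be Gaussian matrices of any types, and let $U=(U_j)$ be Haar unitary or Haar orthogonal matrices, all independent. Let $D=(D_j)$ be deterministic $N\times N$ matrices. For a self-adjoint $*$-polynomial $p$ put
$$P_N=p(X,U,D)\in M_N,\qquad\Pf=p(s,u,D)\in\mathcal M_N .$$
Thus $\nu(P_N-x)$ is the number of eigenvalues of $P_N$ below $x$.

\begin{theorem}\label{thm:count}
There is a constant $C$, depending only on the degree and the number of variables of $p$, such that for all $N$ and all $D$
$$\sup_{x\in\mathbb R}\big|\E\,\nu(P_N-x)-\nu(\Pf-x)\big|\le C .$$
For every $q>0$ there is a constant $C_q$, depending in addition only on $q$, such that for $N\ge2$
$$\mathbb P\Big(\sup_{x\in\mathbb R}\big|\nu(P_N-x)-\nu(\Pf-x)\big|>C_q\log N\Big)\le N^{-q}.$$
\end{theorem}

\begin{proof}
Realize $U_j$ as $\chi(X_j')\chi(X_j'')U_j'$, as in Lemma~\ref{lem:haar}(a), and condition on the $U_j'$. Then $P_N=r(Y)$, where $Y$ is the enlarged Gaussian family and $r(x)$ is a polynomial in deterministic matrices, the variables $x_\alpha$ and the resolvents $(1\pm\ii\sqrt2\,x_\alpha)^{-1}$. By Lemma~\ref{lem:haar}(b), applied to one index at a time, $r(s)$ has the same law as $\Pf$ for every value of the $U_j'$.

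Say that an expression has a representation of size $\ell$ if it equals $\mathbf a^*M^{-1}\mathbf b$, where $\mathbf a,\mathbf b\in\mathbb C^\ell$ and $M=M_0+\sum b_\alpha\otimes x_\alpha$, with $M_0\in M_\ell\otimes M_N$ and $b_\alpha\in M_\ell$. We require $M$ to be invertible for all self-adjoint $x_\alpha\in\mathcal M_N$. The resolvents have representations of size $1$. A variable or a deterministic matrix $z$ is represented using $\left(\begin{smallmatrix}1&-z\\0&1\end{smallmatrix}\right)$. Sums and products are represented using, respectively,
$$\begin{pmatrix}M_1&0\\0&M_2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}M_1&-\mathbf b_1\mathbf a_2^*\\0&M_2\end{pmatrix}.$$
So $r/2=\mathbf a^*M^{-1}\mathbf b$, with $\ell$ bounded in terms of the degree and the number of variables of $p$. Consider the self-adjoint pencil
$$\begin{pmatrix}-x&\mathbf b^*&\mathbf a^*\\ \mathbf b&0&-M\\ \mathbf a&-M^*&0\end{pmatrix}$$
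of size $m=2\ell+1$. Its lower right $2\ell\times2\ell$ corner is invertible and unitarily equivalent to its negative, so this corner has $\nu=\ell N$. The Schur complement is $r-x$. By \eqref{eq:sylv}, the pencil has $\nu=\ell N+\nu(r-x)$, both at $Y$ and at $s$. Lemma~\ref{lem:pencil} now gives the first claim. It also gives the second claim for each fixed $x$ and, on replacing $p$ by $-p$, for the right limits at $x$.

Let $x_j=\sup\{x:\nu(\Pf-x)\le j\}$ for $0\le j<N$. On each component of the complement of these points, $\nu(\Pf-x)$ varies by at most $1$. By monotonicity, the supremum over $x$ exceeds the largest discrepancy at the $x_j$ and their right limits by at most $1$. A union bound over these $2N$ values, with $q+2$ in place of $q$, finishes the proof.
\end{proof}

We can now return to infinitesimal freeness. For $f\in\AC$ put
$$\Delta_N(f)=\E\Tr f(P_N)-N\tau_N\big(f(\Pf)\big).$$

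\begin{theorem}\label{thm:inf}
Let $p$ be fixed, and let $D=D(N)$ be matrices of any rank with $\sup_{j,N}\|D_j(N)\|<\infty$.

(a) If the $X_\alpha$ are GUE and the $U_j$ are Haar unitary, then $\Delta_N(f)\to0$ for every $f\in\AC$.

(b) For any of the ensembles, if $\Delta_N(f)$ converges for all polynomials $f$, then there is a bounded, compactly supported $\zeta$ such that $\Delta_N(f)\to\int f'\zeta$ for every $f\in\AC$.
\end{theorem}

\begin{proof}
Integration by parts gives $\Delta_N(f)=\int f'\zeta_N$, where $\zeta_N(x)=\nu(\Pf-x)-\E\nu(P_N-x)$. By Theorem~\ref{thm:count}, $|\zeta_N|\le C$. For large $|x|$ we have $|\zeta_N(x)|\le N\,\mathbb P(\|P_N\|\ge|x|)$. The standard bound $\mathbb P(\|X_\alpha\|>r)\le e^{-cNr^2}$, valid for $r\ge r_0$, then gives the decay required in Lemma~\ref{lem:weak}. This proves (b).

For (a) it remains to check that $\Delta_N(f)\to0$ for polynomials $f$, which is known. Indeed, for a word in GUE and bounded deterministic matrices, the mean normalized trace equals its free value up to $O(N^{-2})$. The same is true for words in Haar unitary and bounded deterministic matrices, whose normalized traces also have variance $O(N^{-2})$; see \cite{Col} and \cite[Chapters 4, 5]{MS}. Conditionally on $U$, the first fact lets us replace $X$ by $s$. The resulting trace is a fixed polynomial in normalized traces of words in $U$ and $D$. The second fact and Taylor's formula then let us replace $U$ by $u$. Thus $\Delta_N(f)=O(1/N)$.
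\end{proof}

When $D$ consists of matrices $\Lambda_j(N)$ and matrix units, and $f(x)=x$, part (a) includes the statement that the $U\Lambda_j(N)U^*$ and the matrix units are free up to $o(1/N)$. This is the form of infinitesimal freeness proved in \cite{Sh}. The existence of the $1/N$ correction, proved there for moments, extends as follows.

\begin{corollary}\label{cor:finite}
Let $A(N)$ be either a family of independent GUE or GOE matrices, or a family $(U\Lambda_j(N)U^*)_j$, where $U$ is Haar unitary and the $\Lambda_j(N)$ are self-adjoint, uniformly bounded and convergent in joint law. Put $a(N)=s$ in the first case and $a(N)=\Lambda(N)$ in the second. Let $E=(E_{ij})_{i,j\le N_0}$ be matrix units and $p$ a self-adjoint polynomial. Then there is a bounded, compactly supported $\zeta$ such that for every $f\in\AC$
$$\E\Tr f\big(p(A(N),E)\big)-N\tau_N\big(f(p(a(N),0))\big)\longrightarrow\int f'\zeta .$$
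\end{corollary}

\begin{proof}
The left side is $\int f'\zeta_N$, with $\zeta_N(x)=\nu(p(a(N),0)-x)-\E\nu(p(A(N),E)-x)$. The matrix $p(A(N),E)-p(A(N),0)$ has bounded rank, so interlacing and Theorem~\ref{thm:count} show that $\zeta_N$ is uniformly bounded. It decays as in the preceding proof.

Let $f$ be a polynomial. The expected traces of the monomials containing a matrix unit converge, by \cite[Lemmas 3.1 and 3.2]{Sh}. The remaining terms cancel in the invariant case, and converge by the genus expansion in the Gaussian case \cite{Mingo}. Now apply Lemma~\ref{lem:weak}.
\end{proof}

\section{Some examples: additive and multiplicative perturbations.}

\subsection{Additive case.}
Let $A$ and $B$ be any self-adjoint $N\times N$ matrices, let $U$ be Haar unitary or Haar orthogonal, and let $I$ be any interval. Theorem~\ref{thm:count} gives
$$\Big|\E\,\#\{\text{eigenvalues of }UAU^*+B\text{ in }I\}-N(\mu^A_N\boxplus\mu^B_N)(I)\Big|\le C$$
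with an absolute constant $C$. The same holds for $X+B$, with $X$ a GUE or GOE matrix and $\mu_N^A$ the semicircle law. If $B$ has $r$ nonzero eigenvalues, interlacing determines this count only up to $O(r)$. The free convolution determines it up to $O(1)$, however many spikes there are and whether or not they are close to the threshold for outliers.

\subsection{Multiplicative case.}
For $A,B\ge0$, the same estimate holds for $B^{1/2}UAU^*B^{1/2}$ with $\mu^A_N\boxtimes\mu^B_N$ in place of the additive convolution. It also holds for the sample covariance matrix $\Sigma G^*\Pi G\Sigma$, with $\mu^A_N$ the corresponding Marchenko--Pastur law and $B=\Sigma^2$. Here $\Sigma\ge0$ is arbitrary, $\Pi$ is a projection, and $G=(X_1+\ii X_2)/\sqrt2$ is a Ginibre matrix. It is complex for types $(0,0)$ and real for types $(1,-1)$.

\subsection{Sharpness.}
Let $X$ be a GUE matrix and $P_N=X$. The largest eigenvalue exceeds $2$ with probability bounded away from zero \cite{TW}, while the semicircle law gives no mass to $[2,\infty)$. So the first bound of Theorem~\ref{thm:count} cannot be improved to $o(1)$, and Theorem~\ref{thm:inf}(a) fails for $f=1_{[2,\infty)}$. For the same matrix, the maximal deviation of the counting function is $(\pi^{-1}+o(1))\log N$ in probability \cite{CFLW}. So the second bound of Theorem~\ref{thm:count} has the right order too.

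Neither hypothesis of Theorem~\ref{thm:inf}(a) can be dropped. For a GOE matrix, $\E\Tr X^2=N+1$, so $\Delta_N(x^2)=1$. For a GUE matrix and the unbounded sequence $D=N^{1/4}E_{11}$, the nonzero eigenvalue of $DXD$ is a standard Gaussian variable. The free model replaces it by a standard semicircular variable, so $\Delta_N(x^4)=3-2=1$.

\end{document}
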